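\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm,mathptmx,esint,hyperref}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\di}{\nabla\cdot}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\skw}{skw}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

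\begin{document}
\title{\Large\bfseries Existence of weak solutions to the Ericksen--Leslie model\\ with point and line defects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-dimensional Ericksen--Leslie equations are studied with the constraint on the director imposed exactly. For a class of convex free energies of growth $p\in[3/2,3)$, $p\neq2$, global weak solutions satisfying the energy inequality are constructed for all data of finite energy. The Ericksen stress appears in divergence form, without a defect measure, and the director may take values in any closed manifold. For $p<2$, where the rotational mobility is assumed to grow with the distortion, the data may contain disclination lines. The proof rests on a new non-concentration estimate for stress tensors, which takes the place of a monotonicity formula.
\end{abstract}
\setcounter{tocdepth}{2}
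\tableofcontents

\section{Introduction}\label{sec:int}
A nematic liquid crystal flows like a viscous fluid while its molecules keep a preferred direction. In the theory of Ericksen~\cite{Er} and Leslie~\cite{Le}, its state is given by a velocity $v$ and a director $d$ of unit length. This constraint is what produces the point defects and disclination lines seen in experiments. It is also the main obstacle to an existence theory, because the elastic stress is of the same order as the free energy density and may concentrate.

In this article, we construct global weak solutions that satisfy the constraint exactly, for large data and for free energies with a nonlinear and anisotropic principal part.

\subsection{Review of known results}
Most existence results replace the constraint by a double-well potential with a fixed parameter. This approach is due to Lin and Liu~\cite{LL1,LL2} and was carried over to the full Leslie stress by Cavaterra, Rocca and Wu~\cite{CRW}. Emmrich and Lasarzik~\cite{EL} treated a class of free energies whose principal part is a small perturbation of a quadratic form with constant coefficients. Their solutions lie in $L^2(0,T;H^2)$, and the constraint is not enforced.

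With the constraint, weak solutions exist in two dimensions (see Lin, Lin and Wang~\cite{LLW} and Hong and Xin~\cite{HX}). In three dimensions, Lin and Wang~\cite{LW} obtained them for the simplified system with the Dirichlet energy when the initial director lies in a hemisphere. The recent work of Brandt and Nguyen~\cite{BN} keeps this hypothesis, and Kortum and Wang~\cite{KW} assume axial symmetry instead. For general data and the Oseen--Frank energy, Lasarzik~\cite{La1,La2} constructed measure-valued and dissipative solutions. All these results concern energies that are quadratic in $\nabla d$, for which a disclination line has infinite energy.

\subsection{Free energy potential}
The Oseen--Frank energy is the second-order term of an expansion for small distortions. It says nothing about the growth of the free energy in a defect core. Ball and Bedford~\cite{BB} therefore proposed subquadratic growth for large $|\nabla d|$, which gives line defects finite energy; see also Canevari, Majumdar and Stroffolini~\cite{CMS}. We know of no existence theory for the hydrodynamics of such a model.

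We consider potentials $F(d,\nabla d)$ that are strictly convex in $\nabla d$ and grow like $|\nabla d|^p$. Our main result, Theorem~\ref{thm:main}, covers two regimes.
\begin{itemize}
\item For $2<p<3$, point defects have finite energy. The Leslie coefficients may be constant, and the anisotropy of $F$ may be arbitrarily large.
\item For $3/2\le p<2$, line defects have finite energy as well. Here we assume that the rotational mobility grows like $|\nabla d|^{2-p}$. With constant mobility, a line moving through the fluid would dissipate energy at an infinite rate.
\end{itemize}
In both regimes there are admissible models, with any positive Frank constants, that agree with Leslie's equations for the Oseen--Frank energy wherever $|\nabla d|$ is below a prescribed threshold (Section~\ref{sec:ex}). The data are subject to no smallness, symmetry or range condition. Parodi's relation is not needed, and the sphere may be replaced by the projective plane or any other closed manifold.

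Exactly quadratic growth is not covered. In particular, we do not settle the problem left open in~\cite{LW}. The compactness theorem behind our proof is false for $p=2$ (Remark~\ref{rem:two}).

\subsection{Outline of the paper}
The proof compares two dimensions. A bounded sequence in $W^{1,p}$ converges uniformly outside sets of dimension about $3-p$, and the director equation allows energy to concentrate only on such sets. On the other hand, the energy-momentum tensor has integrable divergence. We show that it cannot concentrate on sets whose dimension is smaller than the rank of its averages. For our energies this rank is at least $3-\lfloor p\rfloor$, which exceeds $3-p$. No regularity theory is used.

For stationary $p$-harmonic maps, Naber, Valtorta and Veronelli~\cite{NVV} exploited the fact that $p$ is not an integer by means of the monotonicity formula, small-energy regularity and Marstrand's theorem. The link between rank and dimension for a single measure is known from Arroyo-Rabasa, De Philippis, Hirsch and Rindler~\cite{ADHR}. We need a bound that is uniform along a sequence. Its proof is inspired by the entropy averages of Hochman and Shmerkin~\cite{HS} and by Stolyarov's use of heat extensions~\cite{St}. For cones of matrices avoiding the wave cone, equi-integrability results are available (see Gennaioli and Rindler~\cite{GR}); our cones contain singular matrices.

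Section~\ref{sec:pre} contains the notation and the non-concentration estimate. The model and the main results are stated in Section~\ref{sec:model} and proved in Section~\ref{sec:proof}. Section~\ref{sec:more} deals with gradient flows in higher dimensions, and Section~\ref{sec:ex} with examples.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
The space dimension is $N$; whenever a fluid is present, $N=3$. The set $\Omega\subset\R^N$ is open and bounded, and no regularity of $\partial\Omega$ is required. We write $(\nabla d)_{ij}=\partial_jd_i$, take the divergence of a matrix field row by row, and set $\jp S=1+|S|$. The inner products in $L^2(\Omega)$ of vector and matrix fields are $(\cdot,\cdot)$ and $(\cdot:\cdot)$. The spaces $L^2_\sigma$ and $H^1_{0,\sigma}$ are the usual closures of the space $C^\infty_{c,\sigma}$ of solenoidal test functions. For a density $\varrho\ge0$ we write $\varrho(E)=\int_E\varrho$. Generic positive constants are denoted by $c$ and $C$.

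The director takes values in a smooth compact submanifold $\M\subset\R^\ell$ without boundary. Let $P(h)$ be the orthogonal projection onto $T_h\M$ and let $\Pi$ be the nearest-point retraction onto $\M$. Then $D\Pi(h)=P(h)$ and
\begin{equation}\label{normal}
|(I-P(h))(h'-h)|\le C|h'-h|^2\qquad\text{for }h,h'\in\M.
\end{equation}
Every $d\in W^{1,p}(\Omega;\M)$ satisfies $P(d)\nabla d=\nabla d$.

We use the following form of Ioffe's theorem~\cite{Io}. Let $f(x,y,z)\ge0$ be a Carath\'eodory function that is convex in $z$. Then $\int f(x,y_n,z_n)$ is lower semicontinuous when $y_n$ converges in measure and $z_n$ converges weakly in $L^1$.

\subsection{A non-concentration estimate}
Let $\T=\R^N/\mathbb Z^N$. Functions on $\T$ are identified with periodic functions on $\R^N$.

\begin{lemma}\label{lem:key}
Let $m\in\{1,\dots,N\}$, $0<\alpha<N-m+1$ and $\delta,K>0$. Let $\varrho:\T\to[1,\infty)$ and $\Sigma:\T\to\R^{N\times N}$ satisfy
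\begin{equation}\label{cone}
|\Sigma|\le K\varrho,\qquad \tr(\Sigma R)\le-\delta\varrho\quad\text{for all orthogonal projections $R$ of rank $m$},
\end{equation}
and $\|\varrho\|_{L^1(\T)}+\|\di\Sigma\|_{L^1(\T)}\le K$. Then there is $C=C(N,m,\alpha,\delta,K)$ such that, for all $\Lambda\ge2$,
\begin{equation}\label{weaktype}
\varrho\Big(\Big\{x\in\T:\ \sup_{0<r\le1}r^{-\alpha}\varrho(B_r(x))>\Lambda\Big\}\Big)\le\frac{C}{\log\Lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Put $f=\di\Sigma$. For $0<t\le1$, let $\varrho_t,\Sigma_t,f_t$ be the convolutions with the heat kernel $\Gamma_t$, and set
\[
G=\Sigma_t/\varrho_t,\qquad b=\nabla\log\varrho_t .
\]
The conditions~\eqref{cone} survive averaging, so $|G|\le K$ and $\tr(GR)\le-\delta$. All integrals below are over $\T$ unless indicated otherwise.

\emph{Step 1: four basic relations.}
First, $\di\Sigma_t=f_t$ gives
\begin{equation}\label{Gb}
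Gb=f_t/\varrho_t-\di G .
\end{equation}
Second, the heat equation and an integration by parts give
\[
\frac{d}{dt}\int\varrho_t|G|^2=\int\big(2G:\Delta\Sigma_t-|G|^2\Delta\varrho_t\big)=-2\int\varrho_t|\nabla G|^2 ,
\]
and hence
\begin{equation}\label{mart}
\int_0^1\!\!\int\varrho_t|\nabla G|^2\,dx\,dt\le K^3/2 .
\end{equation}
Third, the Hessian of $\log\varrho_t(x)+|x|^2/(4t)$ is the covariance matrix of $y/(2t)$ under the probability density $\Gamma_t(x-y)\varrho(y)/\varrho_t(x)$ on $\R^N$. This is Hamilton's matrix inequality~\cite{Ham},
\begin{equation}\label{ham}
\nabla b\ge-\frac1{2t}I .
\end{equation}
Finally, split the convolution $\nabla\Gamma_t*\varrho$ at the distance $t^{1/4}$. The inner part is at most $\frac12t^{-3/4}\varrho_t$ and the outer part is at most $CK$. Since $\varrho_t\ge1$,
\begin{equation}\label{bb}
|b|\le Ct^{-3/4}.
\end{equation}

\emph{Step 2: a weighted Fisher information.}
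Let $\eta\in(0,1)$, to be fixed in Step 3. At most $m-1$ singular values of $G$ are smaller than $\delta/m$. Otherwise the projection $R$ onto $m$ corresponding right singular vectors would satisfy $\tr(GR)>-\delta$. For sufficiently small $\varepsilon=\varepsilon(\eta,\delta,N)>0$, the symmetric matrix
\[
Q=\varepsilon^2(\varepsilon^2I+G^TG)^{-1}
\]
therefore satisfies
\[
Q\ge0,\qquad \tr Q\le m-1+\eta,\qquad|\nabla Q|\le C|\nabla G|,\qquad b\cdot(I-Q)b\le C|b||Gb| .
\]
The last bound follows from $I-Q=(\varepsilon^2I+G^TG)^{-1}G^TG$. Define
\[
a=\frac{N-\alpha}2,\qquad y=\log(t^a\varrho_t),\qquad \chi(z)=\frac1\eta\log\big(1+\exp(\eta z)\big),\qquad w=\chi'(y).
\]
Note that $\chi\ge0$, $0<\chi'<1$ and $0\le\chi''\le\eta\chi'$. We have $\varrho_tb=\nabla\varrho_t$ and $\nabla w=\chi''(y)b$. Integration by parts and~\eqref{ham} yield
\begin{align*}
\int\varrho_tw\,b\cdot Qb&=-\int\varrho_t\big(wQ:\nabla b+w(\di Q)\cdot b+\chi''(y)\,b\cdot Qb\big)\\
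&\le\frac{m-1+\eta}{2t}\int\varrho_tw+C\int\varrho_tw|b||\nabla G| .
\end{align*}
By~\eqref{Gb} and~\eqref{bb},
\[
\int\varrho_tw\,b\cdot(I-Q)b\le C\int\varrho_tw|b||\nabla G|+Ct^{-3/4}\|f\|_{L^1}.
\]
Adding the two estimates and applying Young's inequality, we find
\begin{equation}\label{fisher}
(1-\eta)\int\varrho_tw|b|^2\le\frac{m-1+\eta}{2t}\int\varrho_tw+C\int\varrho_t|\nabla G|^2+Ct^{-3/4}.
\end{equation}

\emph{Step 3: an entropy inequality.}
The function $H(t)=\int\varrho_t\chi(y)$ is nonnegative, $H(1)\le C$, and
\[
H'(t)=\frac at\int\varrho_tw-\int\varrho_t\big(\chi'(y)+\chi''(y)\big)|b|^2\ge\frac at\int\varrho_tw-(1+\eta)\int\varrho_tw|b|^2 .
\]
Since $2a>m-1$, we can fix $\eta$ such that $2a>(1+\eta)(m-1+\eta)/(1-\eta)$. Then~\eqref{fisher} gives
\[
\frac ct\int\varrho_tw\le H'(t)+C\int\varrho_t|\nabla G|^2+Ct^{-3/4}.
\]
We integrate over $(t_0,1)$, use~\eqref{mart}, and let $t_0\to0$:
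\begin{equation}\label{carl}
\int_0^1\!\!\int\varrho_tw\,dx\,\frac{dt}t\le C .
\end{equation}

\emph{Step 4: conclusion.}
Let $E_r=\{x\in\T:\varrho(B_r(x))\ge r^\alpha\}$ and $t=r^2$. If $x\in E_r$, then $\varrho_t\ge cr^{\alpha-N}=ct^{-a}$ on $B_r(x)$. Thus $w\ge c$ on $B_r(x)$, and so $(\Gamma_t*w)(x)\ge c$. Since $\int\varrho_tw=\int\varrho\,(\Gamma_t*w)$, estimate~\eqref{carl} implies
\begin{equation}\label{carl2}
\int_0^1\varrho(E_r)\,\frac{dr}r\le C .
\end{equation}
Let $K'\ge1$ be an upper bound for the mass of unit balls, depending only on $K$ and $N$. Suppose that $\varrho(B_{r_0}(x))>\Lambda r_0^\alpha$ for some $r_0\le1$. Then $r_1=(\Lambda/K')^{1/\alpha}r_0<1$, and $x\in E_r$ for all $r\in[r_0,r_1]$. By Fubini's theorem, the left-hand side of~\eqref{weaktype} times $\alpha^{-1}\log(\Lambda/K')$ is bounded by the integral in~\eqref{carl2}. This proves~\eqref{weaktype} for $\Lambda\ge(2K')^2$. For smaller $\Lambda$ it is trivial.
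\end{proof}

\section{Ericksen--Leslie model and main result}\label{sec:model}
\subsection{Governing equations}
We consider the system
\begin{subequations}\label{EL}
\begin{align}
\partial_tv+(v\cdot\nabla)v+\nabla\mathsf p+\di T^E-\di T^L&=g,\qquad \di v=0,\\
\partial_td+(v\cdot\nabla)d-\sB(d)\nabla v+\gamma(d,\nabla d)\,q&=0,\qquad d\in\M,
\end{align}
\end{subequations}
with $(v,d)=(v_0,d_0)$ at $t=0$ and $(v,d)=(0,d_0)$ on $\partial\Omega$. Let $F=F(h,S)$ be the free energy potential, with partial derivatives $F_h$ and $F_S$. The molecular field, the Ericksen stress and the Leslie stress are
\begin{gather*}
q=P(d)\big(F_h(d,\nabla d)-\di F_S(d,\nabla d)\big),\qquad T^E=\nabla d^TF_S(d,\nabla d),\\
T^L=\sA(d)\nabla v+\sB(d)^*q+\sC(d)q .
\end{gather*}
The linear maps
\[
\sA(h):\R^{3\times3}\to\R^{3\times3},\qquad\sB(h):\R^{3\times3}\to T_h\M,\qquad\sC(h):\R^\ell\to\R^{3\times3}
\]
depend smoothly on $h\in\M$, and $\sB^*$ is the adjoint of $\sB$. Leslie's equations have this form, and Parodi's relation corresponds to $\sC=0$ (Section~\ref{sec:leslie}).

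We assume dissipativity: there are $\gamma_0,c>0$ such that
\begin{equation}\label{diss}
(\sA(h)L+\sC(h)q):L+\gamma_0|q|^2\ge c\big(|L_{\sym}|^2+|q|^2\big)
\end{equation}
for all $h\in\M$, $q\in\R^\ell$ and trace-free $L$. The mobility $\gamma$ is continuous and satisfies, for $h\in\M$,
\begin{equation}\label{mob}
\gamma\ge\gamma_0,\qquad c\jp S^{(2-p)_+}\le\gamma(h,S)\le C\jp S^{(2-p)_+}.
\end{equation}
For $p>2$ it may thus be constant. The dissipation rate is
\[
\D=\int_\Omega\Big((\sA(d)\nabla v+\sC(d)q):\nabla v+\gamma(d,\nabla d)|q|^2\Big).
\]

\subsection{A class of free energy potentials}
Let $1<p<N$ be \emph{not an integer}, and put $m=\lfloor p\rfloor+1$. We assume that $F\in C^2(\R^\ell\times\R^{\ell\times N})$ has the following properties for all $h\in\M$ and all $S$.
\begin{itemize}
\item[(F1)] The function $F(h,\cdot)$ is strictly convex.
\item[(F2)] We have $F\ge c\jp S^p$ and
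\[
F+|F_h|+|F_{hh}|+\jp S\big(|F_S|+|F_{Sh}|\big)+\jp S^2|F_{SS}|\le C\jp S^p .
\]
\item[(F3)] There is $\delta\in(0,1)$ such that $(SR):F_S\le(m-\delta)F$ for all orthogonal projections $R$ of $\R^N$ of rank $m$.
\end{itemize}
Adding a constant to $F$ does not change the equations. The lower bound in (F2) and condition (F3) are therefore restrictions only for large $|S|$.

If $N=3$ and $2<p<3$, then (F3) reads $S:F_S\le(3-\delta)F$. By Euler's identity, this holds for every $p$-homogeneous leading part. For isotropic leading parts, (F3) holds for all $N$ and $p$, because $(SR):\partial_S|S|^p\le p|S|^p$ and $p<m$.

The energy-momentum tensor
\[
\Sigma(d)=\nabla d^TF_S(d,\nabla d)-F(d,\nabla d)\,I
\]
satisfies, by (F2) and (F3),
\begin{equation}\label{Sig}
|\Sigma(d)|\le CF,\qquad\tr(\Sigma(d)R)\le-\delta F .
\end{equation}
For $d\in W^{1,p}(\Omega;\M)$ we set
\[
\F(d)=\int_\Omega F(d,\nabla d),\qquad\F'(d)[\psi]=\int_\Omega\big(F_S(d,\nabla d):\nabla\psi+F_h(d,\nabla d)\cdot\psi\big).
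\]
We call $q\in L^2(\Omega;\R^\ell)$ the \emph{molecular field} of $d$ if
\begin{equation}\label{outer}
\F'(d)[P(d)\psi]=(q,\psi)\qquad\text{for all }\psi\in C_c^\infty(\Omega;\R^\ell).
\end{equation}
It is unique if it exists. By mollification, \eqref{outer} extends to all compactly supported $\psi\in W^{1,p}\cap L^\infty$. In particular, $q=P(d)q$. Given $d_0\in W^{1,p}(\Omega;\M)$, the admissible class is
\[
\A=\{d\in W^{1,p}(\Omega;\M):d-d_0\in W^{1,p}_0(\Omega;\R^\ell)\}.
\]

\subsection{Existence of weak solutions}
\begin{definition}[Weak solution]\label{def:weak}
A pair $(v,d)$ is a weak solution to~\eqref{EL} if the following holds.
\begin{itemize}
\item[(i)] We have $v\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1_{0,\sigma})$ and $d\in C_w([0,T];W^{1,p})$, with $d(t)\in\A$ for all $t$.
\item[(ii)] For almost all $t$, the map $d(t)$ has a molecular field $q(t)$, and $\sqrt{\gamma(d,\nabla d)}\,q\in L^2(\Omega\times(0,T))$.
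\item[(iii)] For all $t\in[0,T]$, $\varphi\in C^\infty_{c,\sigma}$ and $\psi\in C_c^\infty(\Omega;\R^\ell)$,
\begin{align}
(v(t)-v_0,\varphi)&=\int_0^t\Big((v\otimes v+T^E-T^L:\nabla\varphi)+\langle g,\varphi\rangle\Big),\label{wv}\\
(d(t)-d_0,\psi)&=\int_0^t\Big((d,(v\cdot\nabla)\psi)+(\sB(d)\nabla v-\gamma(d,\nabla d)q,\psi)\Big).\label{wd}
\end{align}
\end{itemize}
\end{definition}
All terms are well defined, since $T^E\in L^\infty(0,T;L^1)$, $T^L\in L^2(0,T;L^2)$ and $\gamma(d,\nabla d)\in L^\infty(0,T;L^1)$.

\begin{theorem}[Existence of weak solutions]\label{thm:main}
Let $N=3$, $p\in[3/2,3)$ and $p\ne2$. Assume~\eqref{diss}, \eqref{mob} and (F1)--(F3). For all $T>0$, $v_0\in L^2_\sigma$, $d_0\in W^{1,p}(\Omega;\M)$ and $g\in L^2(0,T;(H^1_{0,\sigma})^*)$, there is a weak solution to~\eqref{EL} such that
\begin{equation}\label{energy}
\frac12\|v(t)\|_{L^2}^2+\F(d(t))+\int_0^t\D\le\frac12\|v_0\|_{L^2}^2+\F(d_0)+\int_0^t\langle g,v\rangle
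\end{equation}
for all $t\in[0,T]$. If $p>2$, the solution also satisfies
\begin{equation}\label{stat}
\di\Sigma(d)=-\nabla d^Tq\qquad\text{in distributions, for almost all }t .
\end{equation}
\end{theorem}

By~\eqref{stat}, the solutions for $p>2$ also satisfy the formulation of~\cite{EL}, in which $\di T^E$ is replaced by $-\nabla d^Tq$. The main tool is the following result, valid in every dimension.

\begin{theorem}[Strong compactness]\label{thm:comp}
Let $1<p<N$ be not an integer, and assume (F1)--(F3). Let $d_n\in W^{1,p}(\Omega;\M)$ have molecular fields $q_n$, and let $d_n\to d$ in $L^1(\Omega)$. Suppose that, for some functions $\beta_n\ge0$,
\[
\sup_n\Big(\F(d_n)+\|q_n\|_{L^2}+\|\beta_n\|_{L^1}+\big\|\di(\Sigma(d_n)-\beta_nI)\big\|_{L^1}\Big)<\infty .
\]
Then $d_n\to d$ strongly in $W^{1,p}_{\rm loc}(\Omega)$.
\end{theorem}

\begin{remark}\label{rem:two}
The theorem fails for $N=3$, $p=2$, $\M=\mathbb S^2$ and $F=1+|S|^2$. Let $d_n(x)$ be the inverse stereographic projection of $n(x_1+ix_2)$. Then $q_n=0$ and $\di\Sigma(d_n)=0$, and the energies are bounded, but they concentrate on the $x_3$-axis.
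\end{remark}

\section{Approximation and proof of the main result}\label{sec:proof}
We first prove Theorem~\ref{thm:comp}. We then introduce a scheme that alternates between relaxing the director, solving a Galerkin problem for the fluid, and transporting the director. After deriving a priori estimates, we pass to the limit.

\subsection{Strong compactness}
\begin{proof}[Proof of Theorem~\ref{thm:comp}]
The maps $d_n$ converge weakly in $W^{1,p}$ and strongly in every $L^r$, $r<\infty$. Fix concentric balls $B\Subset B'\Subset\Omega$, where $B'$ has radius less than $1/4$. Let $0\le\zeta\in C_c^\infty(B)$, and let $0\le\xi\in C_c^\infty(B')$ be equal to one near $\overline B$.

\emph{Step 1: $d_n$ is close to a fixed Lipschitz map where the energy is located.}
Extend
\[
\varrho_n=1+\xi\,(F(d_n,\nabla d_n)+\beta_n),\qquad\Sigma_n=\xi\,(\Sigma(d_n)-\beta_nI)-I
\]
periodically from a unit cube containing $B'$. By~\eqref{Sig}, they satisfy the assumptions of Lemma~\ref{lem:key} uniformly in $n$. Since $m-1<p$, we can fix
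\[
N-p<\alpha<N-m+1 .
\]
Let $Y_n(\Lambda)$ be the set in~\eqref{weaktype} for $\varrho_n$. Denote by $u_r(x)$ the mean of a function $u$ over $B_r(x)$. Let $x\in B\setminus Y_n(\Lambda)$ be a Lebesgue point of $d_n$, and let $r$ be small. Poincar\'e's inequality on the balls of radii $r_i=2^{-i}r$ gives
\[
|d_n(x)-(d_n)_r(x)|\le C\sum_{i\ge0}r_i\Big(\fint_{B_{r_i}(x)}|\nabla d_n|^p\Big)^{1/p}\le C\Lambda^{1/p}r^{1-(N-\alpha)/p}.
\]
The last exponent is positive. For fixed $r$, we have $(d_n)_r\to d_r$ uniformly on $B$. As $\M$ is bounded, Lemma~\ref{lem:key} yields
\[
\limsup_{n\to\infty}\int_B|d_n-d_r|\varrho_n\le\frac C{\log\Lambda}+C\Lambda^{1/p}r^{1-(N-\alpha)/p}.
\]
Letting first $r\to0$ and then $\Lambda\to\infty$, we obtain
\begin{equation}\label{tight}
\lim_{r\to0}\limsup_{n\to\infty}\int_B|d_n-d_r|\jp{\nabla d_n}^p=0 .
\end{equation}

\emph{Step 2: testing the equation.}
Take $\psi=\zeta(d_n-d_r)$ in~\eqref{outer} for $d_n$. By (F2),
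\[
\Big|\int\zeta F_S(d_n,\nabla d_n):\big(\nabla d_n-P(d_n)\nabla d_r\big)\Big|\le C\int_B|d_n-d_r|\jp{\nabla d_n}^p+C\|d_n-d_r\|_{L^2(B)} .
\]
Moreover,
\[
\|P(d_n)\nabla d_r-\nabla d\|_{L^p(B)}\le\|\nabla d_r-\nabla d\|_{L^p(B)}+\|(P(d_n)-P(d))\nabla d\|_{L^p(B)},
\]
and the last term tends to zero by dominated convergence. With~\eqref{tight}, it follows that
\[
\int\zeta F_S(d_n,\nabla d_n):(\nabla d_n-\nabla d)\to0 .
\]
Since $F_S(d_n,\nabla d)\to F_S(d,\nabla d)$ in $L^{p'}$, the nonnegative functions
\[
e_n=\big(F_S(d_n,\nabla d_n)-F_S(d_n,\nabla d)\big):(\nabla d_n-\nabla d)
\]
satisfy $\zeta e_n\to0$ in $L^1$.

\emph{Step 3: conclusion.}
Convexity, (F2) and Young's inequality give
\begin{equation}\label{en}
e_n\ge c|\nabla d_n|^p-C\jp{\nabla d}^p .
\end{equation}
Every subsequence has a further subsequence along which $d_n\to d$ and $e_n\to0$ almost everywhere on $\{\zeta>0\}$. At such a point, $\nabla d_n(x)$ is bounded by~\eqref{en}, and by (F1) its only cluster point is $\nabla d(x)$. Inequality~\eqref{en} also shows that $\zeta|\nabla d_n|^p$ is equi-integrable. Vitali's theorem gives $\int\zeta|\nabla d_n-\nabla d|^p\to0$.
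\end{proof}

\subsection{The approximation scheme}\label{sec:scheme}
From now on, the assumptions of Theorem~\ref{thm:main} are in force. Choose $\varphi_1,\varphi_2,\ldots$ dense in $C^\infty_{c,\sigma}$ with respect to the $C^1$-norm, and let $V_n$ be the span of the first $n$ of them. The step size $\tau=\tau_n\le1$, with $T/\tau\in\mathbb N$, will be fixed in Proposition~\ref{prop:apri}.

\emph{Relaxation.} We use implicit minimisation, as in~\cite{BCGS}, with an averaged mobility. Put $\theta=p/(2-p)$ if $p<2$ and $\theta=1$ if $p>2$. Let $\kappa_\tau(x)=c\tau^{-3}\exp(-|x|/\tau)$ have integral one. Given $\tilde d\in\A$, extend $\gamma(\tilde d,\nabla\tilde d)$ by $\gamma_0$ outside $\Omega$ and define
\begin{equation}\label{ghat}
\hat\gamma=\big(\kappa_\tau*\gamma(\tilde d,\nabla\tilde d)^\theta\big)^{1/\theta}.
\end{equation}
Then $\hat\gamma\ge\gamma_0$ and $|\nabla\log\hat\gamma|\le1/\tau$. For $0<s\le\tau$, consider
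\begin{equation}\label{min}
j(s)=\min_{d\in\A}\Big(\F(d)+\frac1{2s}\int_\Omega\frac{|d-\tilde d|^2}{\hat\gamma}\Big).
\end{equation}
The direct method provides a minimiser $d_s$. Set
\[
u_s=\frac{\tilde d-d_s}s,\qquad q_s=\frac{P(d_s)u_s}{\hat\gamma},\qquad\beta_s=\frac{s|u_s|^2}{2\hat\gamma},\qquad D_s=\int_\Omega\frac{|u_s|^2}{\hat\gamma}.
\]

\begin{lemma}\label{lem:relax}
The map $d_s$ has the molecular field $q_s$, and
\begin{gather}
\F(d_s)+\|\beta_s\|_{L^1}\le\F(\tilde d),\qquad\di\Sigma(d_s)=-\nabla d_s^Tq_s,\label{inner}\\
\big\|\di(\Sigma(d_s)-\beta_sI)\big\|_{L^1}\le C\Big(D_s+\frac\tau s\F(\tilde d)\Big).\label{force}
\end{gather}
Moreover, there is a step function $s:(0,2)\to(0,\tau]$ with $s(\sigma)=\tau$ for $\sigma>1$ and $s(\sigma)\ge(\sigma-1/n)\tau$ for $\sigma\le1$, such that
\begin{equation}\label{DG}
\F(d_\tau)+\frac\tau2\int_0^2D_{s(\sigma)}\,d\sigma\le\F(\tilde d).
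\end{equation}
\end{lemma}

\begin{proof}
Comparison with $\tilde d$ gives the inequality in~\eqref{inner}. The variations $\Pi(d_s+\varepsilon\psi)$ give~\eqref{outer}. The variations $d_s\circ(\mathrm{id}+\varepsilon X)$, $X\in C_c^\infty(\Omega;\R^3)$, give
\[
\int\Sigma(d_s):\nabla X=\int\hat\gamma^{-1}u_s\cdot(\nabla d_sX),
\]
which is the identity in~\eqref{inner}. Here the last term of~\eqref{min} is differentiable, because the varied maps are bounded and differentiable in $L^p$ at $\varepsilon=0$.

Inserting $\nabla d_s=\nabla\tilde d-s\nabla u_s$, we find
\[
\di(\Sigma(d_s)-\beta_sI)=-\hat\gamma^{-1}\nabla\tilde d^Tu_s+\beta_s\nabla\log\hat\gamma .
\]
The last term has $L^1$-norm at most $D_s$. For $p>2$, the first term is bounded by $C(|u_s|^2/\hat\gamma+|\nabla\tilde d|^2)$, and~\eqref{force} follows.

Let $p<2$. Extend $u_s$, $\nabla\tilde d$ and $\nabla d_s$ by zero, and cover $\Omega$ by a grid of cubes $Z$ of side $\tau$. Define $\rho$ by $\rho^{2-p}=\min_Z\hat\gamma$. On $Z$, the function $\hat\gamma$ is comparable to $\rho^{2-p}$, so $\hat\gamma^\theta$ is comparable to $\rho^p$. By~\eqref{mob} and~\eqref{ghat}, we have $\fint_Z|\nabla\tilde d|^p\le C\rho^p$. Since $p\ge3/2$, we have $p'\le3p/(3-p)$, and the inequalities of H\"older and Sobolev give
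\begin{align*}
\fint_Z\frac{|u_s||\nabla\tilde d|}{\hat\gamma}&\le C\rho^{p-1}\Big(\fint_Z|u_s|^{p'}\Big)^{1/p'}\\
&\le C\rho^{p-1}\Big(\fint_Z|u_s|^2\Big)^{1/2}+C\frac\tau s\rho^{p-1}\Big(\fint_Z|\nabla\tilde d-\nabla d_s|^p\Big)^{1/p}\\
&\le C\fint_Z\frac{|u_s|^2}{\hat\gamma}+C\frac\tau s\fint_Z\big(\hat\gamma^\theta+|\nabla d_s|^p\big).
\end{align*}
The integral of $\hat\gamma^\theta$ over the union of the cubes is at most $C\F(\tilde d)$. Summation proves~\eqref{force}.

The last assertion is De Giorgi's variational interpolation (see~\cite[Ch.~3]{AGS}). The function $j$ is nonincreasing and bounded by $\F(\tilde d)$. Using $d_s$ as a competitor for nearby parameters shows that $j'(s)=-D_s/2$ wherever $j$ is differentiable. Hence
\[
\F(d_\tau)+\frac\tau2D_\tau+\frac12\int_0^\tau D_s\,ds=j(\tau)-\int_0^\tau j'\le\F(\tilde d).
\]
In each interval $((i-1)\tau/n,i\tau/n)$, $1\le i\le n$, choose $s_i$ such that $D_{s_i}$ does not exceed the mean of $D_s$ over that interval. Set $s(\sigma)=s_i$ for $(i-1)/n<\sigma\le i/n$.
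\end{proof}

\emph{Transport.} For $d\in\A$ and $v\in V_n$, let $X_s$ be the flow of the time-independent field $v$. It preserves volume and is the identity near $\partial\Omega$. Define
\[
\mathcal T_\tau(d,v)=\Pi(d+\tau\sB(d)\nabla v)\circ X_\tau^{-1},\qquad\Lc(d;v)=\F'(d)[\sB(d)\nabla v]-(T^E:\nabla v),
\]
where $T^E$ is evaluated at $d$.

\begin{lemma}\label{lem:trans}
For all $n$ and $K$ there is $C_{n,K}$ with the following property. If $v\in V_n$, $d\in\A$, $\|v\|_{L^2}+\F(d)\le K$ and $C_{n,K}\tau\le1$, then $\tilde d=\mathcal T_\tau(d,v)$ belongs to $\A$ and
\begin{gather}
\F(\tilde d)\le\F(d)+\tau\Lc(d;v)+C_{n,K}\tau^2,\label{t1}\\
\big|(\tilde d-d,\psi)-\tau(\sB(d)\nabla v,\psi)-\tau(d,(v\cdot\nabla)\psi)\big|\le C_{n,K}\tau^2\|\psi\|_{C^2},\label{t2}\\
|X_\tau-\mathrm{id}|\le C_{n,K}\tau,\qquad|(\nabla\tilde d)\circ X_\tau-\nabla d|\le C_{n,K}\tau\jp{\nabla d},\label{t3}
\end{gather}
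for all $\psi\in C_c^\infty(\Omega;\R^\ell)$.
\end{lemma}

\begin{proof}
All norms on $V_n$ are equivalent. Put $y_s=\Pi(d+s\sB(d)\nabla v)$ and $S_s=\nabla y_s(\nabla X_s)^{-1}$. For small $s$, the first two $s$-derivatives of $y_s$ are bounded, and those of $S_s$ are bounded by a multiple of $\jp{\nabla d}$. This proves~\eqref{t3} and shows that $\jp{S_s}$ and $\jp{\nabla d}$ are comparable. At $s=0$,
\[
\partial_sy_s=\sB(d)\nabla v,\qquad\partial_sS_s=\nabla(\sB(d)\nabla v)-\nabla d\,\nabla v .
\]
A change of variables gives $\F(\tilde d)=\int F(y_\tau,S_\tau)$ and $(\tilde d,\psi)=(y_\tau,\psi\circ X_\tau)$. Taylor's formula and (F2) now yield~\eqref{t1} and~\eqref{t2}.
\end{proof}

\emph{The scheme.} Let $\tilde d^0=d_0$, let $v^0$ be the $L^2$-projection of $v_0$ onto $V_n$, and let $g^k$ be the mean of $g$ over $((k-1)\tau,k\tau)$. For $k=1,\dots,T/\tau$, we proceed as follows.
\begin{enumerate}
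\item Apply Lemma~\ref{lem:relax} to $\tilde d=\tilde d^{k-1}$. Write $\gamma^k=\hat\gamma$, $d^k=d_\tau$, $u^k=u_\tau$, and
\[
\bar q^k=\frac12\int_0^2q_{s(\sigma)}\,d\sigma,\qquad\bar D^k=\frac12\int_0^2D_{s(\sigma)}\,d\sigma .
\]
\item Find $v^k\in V_n$ such that, for all $\varphi\in V_n$,
\begin{multline}\label{fluid}
\frac1\tau(v^k-v^{k-1},\varphi)+((v^{k-1}\cdot\nabla)v^k,\varphi)\\
+(\sA(d^k)\nabla v^k+\sC(d^k)\bar q^k:\nabla\varphi)+\Lc(d^k;\varphi)=\langle g^k,\varphi\rangle .
\end{multline}
This linear problem is uniquely solvable, by~\eqref{diss} with $q=0$.
\item Set $\tilde d^k=\mathcal T_\tau(d^k,v^k)$.
\end{enumerate}

\subsection{Energy inequality and a priori estimates}
Set
\[
\E^k=\frac12\|v^k\|_{L^2}^2+\F(\tilde d^k),\qquad\D^k=(\sA(d^k)\nabla v^k+\sC(d^k)\bar q^k:\nabla v^k)+\bar D^k .
\]
Jensen's inequality gives
\begin{equation}\label{jensen}
\bar D^k\ge\int_\Omega\gamma^k|\bar q^k|^2\ge\gamma_0\|\bar q^k\|_{L^2}^2 .
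\end{equation}
Together with~\eqref{diss} and Korn's inequality, this implies
\begin{equation}\label{coerc}
\D^k\ge c\big(\|\nabla v^k\|_{L^2}^2+\bar D^k\big).
\end{equation}

\begin{proposition}\label{prop:apri}
There are $K$, independent of $n$, and step sizes $\tau_n\to0$ with $C_{n,K}\tau_n\le1/n$, such that the scheme is well defined, Lemma~\ref{lem:trans} applies at every step, and
\begin{equation}\label{den}
\E^k+\frac12\|v^k-v^{k-1}\|_{L^2}^2+\tau\D^k\le\E^{k-1}+\tau\langle g^k,v^k\rangle+\frac\tau n .
\end{equation}
With $C$ independent of $n$,
\begin{equation}\label{apri}
\max_k\E^k+\sum_k\Big(\|v^k-v^{k-1}\|_{L^2}^2+\tau\|\nabla v^k\|_{L^2}^2+\tau\bar D^k\Big)\le C .
\end{equation}
\end{proposition}

\begin{proof}
Testing~\eqref{fluid} with $\tau v^k$ and adding~\eqref{DG}, we obtain
\begin{multline}\label{pre}
\frac12\|v^k\|_{L^2}^2+\F(d^k)+\tau\Lc(d^k;v^k)+\frac12\|v^k-v^{k-1}\|_{L^2}^2+\tau\D^k\\
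\le\E^{k-1}+\tau\langle g^k,v^k\rangle .
\end{multline}
By~\eqref{coerc}, we have $\langle g^k,v^k\rangle\le\frac12\D^k+C_0\|g^k\|^2$, with the norm of $(H^1_{0,\sigma})^*$. Put
\[
E_*=\frac12\|v_0\|_{L^2}^2+\F(d_0)+C_0\int_0^T\|g\|^2+T .
\]
Suppose that~\eqref{den} holds for all steps before the $k$-th. Then $\E^{k-1}+C_0\tau\|g^k\|^2\le E_*$, and so $\F(d^k)\le E_*$. Hence $|\Lc(d^k;v^k)|\le C_n'E_*\|v^k\|_{L^2}$ for a constant $C'_n$ depending on $n$. If $C_n'E_*\tau\le1$, then~\eqref{pre} gives $\frac12\|v^k\|_{L^2}^2\le E_*+\|v^k\|_{L^2}$. Thus $\|v^k\|_{L^2}+\F(d^k)\le K$, where $K$ depends only on $E_*$.

Fix $\tau_n\le1/n$ with $C_n'E_*\tau_n\le1$ and $C_{n,K}\tau_n\le1/n$. Then~\eqref{t1} turns~\eqref{pre} into~\eqref{den}, which completes the induction. Summing~\eqref{den} and using~\eqref{coerc} gives~\eqref{apri}.
\end{proof}

\subsection{Convergence of the approximate solutions}
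For $t\in((k-1)\tau,k\tau]$, define the step functions
\[
(v_n,\tilde d_n,\gamma_n,\bar q_n,g_n)(t)=(v^k,\tilde d^{k-1},\gamma^k,\bar q^k,g^k),
\]
and put $(v_n,\tilde d_n)(0)=(v^0,d_0)$. Let $d_n^\sigma,u_n^\sigma,q_n^\sigma,D_n^\sigma$ be the quantities of Lemma~\ref{lem:relax} at the $k$-th step, with $s=s(\sigma)$. For $\sigma>1$ they do not depend on $\sigma$, and we then omit the superscript. By~\eqref{apri} and~\eqref{ghat},
\begin{equation}\label{bounds}
\int_0^T\!\!\int_0^2D_n^\sigma\,d\sigma\,dt\le C,\qquad\sup_t\|\gamma_n(t)\|_{L^3(\Omega)}\le C .
\end{equation}
For the second bound, note that $\theta\ge3$ if $p<2$ and that $\gamma$ is bounded if $p>2$.

\begin{proposition}\label{prop:weak}
There are a subsequence and a pair $(v,d)$ satisfying Definition~\ref{def:weak}(i) such that
\begin{itemize}
\item[(a)] $v_n\rightharpoonup v$ in $L^2(0,T;H^1_{0,\sigma})$, $v_n\to v$ in $L^2(0,T;L^2)$, and $v_n(t)\rightharpoonup v(t)$ in $L^2$ for all $t$;
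\item[(b)] $\tilde d_n(t)$ and $d_n^\sigma(t)$ converge to $d(t)$ weakly in $W^{1,p}$ and strongly in every $L^r$, $r<\infty$, for all $t>0$ and all $\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\tilde d^{k-1}-d^k=\tau u^k$, estimate~\eqref{t2} gives
\begin{equation}\label{dd}
\frac1\tau(\tilde d^k-\tilde d^{k-1},\psi)=(d^k,(v^k\cdot\nabla)\psi)+(\sB(d^k)\nabla v^k-u^k,\psi)+O\big(\|\psi\|_{C^2}/n\big).
\end{equation}
By the Cauchy--Schwarz inequality and~\eqref{bounds}, $\|u_n^\sigma\|_{L^1}^2\le CD_n^\sigma$. From~\eqref{dd}, \eqref{fluid} and~\eqref{apri} we infer that, for fixed $\psi$, fixed $i$ and $n\ge i$,
\begin{equation}\label{equi}
|(\tilde d_n(t)-\tilde d_n(t'),\psi)|+|(v_n(t)-v_n(t'),\varphi_i)|\le C_{\psi,i}\,(|t-t'|+\tau)^{1/2}.
\end{equation}
The Arzel\`a--Ascoli argument yields weak convergence of $\tilde d_n(t)$ and $v_n(t)$ for all $t$, with weakly continuous limits. The maps $\tilde d_n(t)-d_0$ are bounded in $W_0^{1,p}\cap L^\infty$, so they converge strongly in $L^r$. Since $sD_s\le2\F(\tilde d)$, we also have $\|d_n^\sigma-\tilde d_n\|_{L^1}\le C\sqrt\tau$. This proves (b).

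By compactness of the embedding $H^1_{0,\sigma}\subset L^2_\sigma$, for each $\eta>0$ there are $C_\eta$ and $i_\eta$ such that
\[
\|w\|_{L^2}\le\eta\|\nabla w\|_{L^2}+C_\eta\sum_{i\le i_\eta}|(w,\varphi_i)|\qquad\text{for }w\in H^1_{0,\sigma}.
\]
Taking $w=v_n-v$ gives the strong convergence in (a).
\end{proof}

\begin{proposition}\label{prop:strong}
For every $\Omega'\Subset\Omega$,
\begin{equation}\label{strong}
\int_0^T\!\!\int_0^2\|\nabla d_n^\sigma-\nabla d\|_{L^p(\Omega')}^p\,d\sigma\,dt\to0 .
\end{equation}
In particular, $\nabla d_n\to\nabla d$ in $L^p(\Omega'\times(0,T))$. Moreover, $\sqrt{\gamma_n}\to\sqrt{\gamma(d,\nabla d)}$ in $L^2(\Omega\times(0,T))$.
\end{proposition}

\begin{proof}
Let $I_n(t,\sigma)$ be the integrand in~\eqref{strong}; it is uniformly bounded. Fix $t$, $\sigma$ and $\Lambda>0$. Along any subsequence with $D_n^\sigma(t)\le\Lambda$, the maps $d_n^\sigma(t)$ satisfy the assumptions of Theorem~\ref{thm:comp}. Indeed, this follows from Lemma~\ref{lem:relax}, because $\|q_n^\sigma\|_{L^2}^2\le D_n^\sigma/\gamma_0$ and $\tau/s(\sigma)$ stays bounded as $n\to\infty$. Hence $I_n\mathbf 1_{\{D_n^\sigma\le\Lambda\}}\to0$ pointwise.

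By~\eqref{bounds}, the set $\{D_n^\sigma>\Lambda\}$ has measure at most $C/\Lambda$. Dominated convergence gives $\limsup_n\iint I_n\le C/\Lambda$, and~\eqref{strong} follows.

For $t>\tau$, estimate~\eqref{t3} shows that $\nabla\tilde d_n(t)$ differs from $(\nabla d_n(t-\tau))\circ X_{n,t}^{-1}$ by at most $C/n$ in $L^p(\Omega)$. The maps $X_{n,t}$ preserve volume and tend to the identity uniformly. Approximating $\nabla d$ in $L^p$ by continuous functions, we see that $\nabla\tilde d_n\to\nabla d$ in $L^p(\Omega'\times(0,T))$ for every $\Omega'\Subset\Omega$.

By~\eqref{mob}, the functions $\gamma(\tilde d_n,\nabla\tilde d_n)^\theta$ then converge to $\gamma(d,\nabla d)^\theta$ in $L^1(\Omega'\times(0,T))$. They are also bounded in $L^\infty(0,T;L^1(\Omega))$, so their convolutions with $\kappa_\tau$ converge locally in $L^1$ to the same limit. Thus $\gamma_n\to\gamma(d,\nabla d)$ in measure, and~\eqref{bounds} gives the last assertion.
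\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We write $\gamma$ for $\gamma(d,\nabla d)$. By Proposition~\ref{prop:strong}, every continuous function of $(x,d_n^\sigma,\nabla d_n^\sigma)$ that has compact support in $x$ and is bounded by $C\jp{\nabla d_n^\sigma}^p$ converges in $L^1$ with respect to $(x,t,\sigma)$.

\emph{The molecular field.}
Along a subsequence, $q_n$ and $\bar q_n$ converge weakly in $L^2(\Omega\times(0,T))$. Write~\eqref{outer} for $d_n^\sigma$ and average over $\sigma\in(1,2)$ or over $\sigma\in(0,2)$, respectively. Passing to the limit, we see that both weak limits satisfy~\eqref{outer} for $d(t)$, for almost all $t$. They therefore coincide with the molecular field $q(t)$ of $d(t)$.

The functions $\sqrt{\gamma_n}\,q_n$ are bounded in $L^2$, and by Proposition~\ref{prop:strong} their weak limit is $\sqrt\gamma\,q$. This proves Definition~\ref{def:weak}(ii), and it shows that $\gamma_nq_n\rightharpoonup\gamma q$ in $L^1$.

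\emph{The director equation.}
We have $u_n=\gamma_nq_n+(I-P(d_n))u_n$. By~\eqref{normal}, \eqref{bounds} and Proposition~\ref{prop:weak}(b),
\[
\int_0^T\!\!\int_\Omega|(I-P(d_n))u_n|\le C\Big(\int_0^T\!\!\int_\Omega\gamma_n|\tilde d_n-d_n|^2\Big)^{1/2}\Big(\int_0^TD_n\Big)^{1/2}\to0 .
\]
Hence $u_n\rightharpoonup\gamma q$ in $L^1$. Summing~\eqref{dd} over $k$ and passing to the limit gives~\eqref{wd}.

\emph{The momentum equation.}
Sum~\eqref{fluid} over $k$, with $\varphi=\varphi_i$. By~\eqref{apri}, the step functions with values $v^{k-1}$ also converge to $v$ in $L^2(0,T;L^2)$, so the convection term converges. The terms containing $\sA$ and $\sC$ are products of weakly and strongly convergent factors. Finally, $\Lc(d_n;\varphi)\to\Lc(d;\varphi)$ in $L^1(0,T)$, and~\eqref{outer} with $\psi=\sB(d)\nabla\varphi$ shows that
\[
\Lc(d;\varphi)=(\sB(d)^*q-T^E:\nabla\varphi).
\]
This proves~\eqref{wv} for each $\varphi_i$, and by density for all $\varphi\in C^\infty_{c,\sigma}$.

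\emph{The energy inequality.}
Sum~\eqref{den} up to $k=\lceil t/\tau\rceil$. By~\eqref{equi} and~\eqref{dd}, $v^k\rightharpoonup v(t)$ in $L^2$ and $\tilde d^k\rightharpoonup d(t)$ in $W^{1,p}$. By~\eqref{jensen}, the dissipation is at least the integral of
\[
\Big[(\sA(d_n)\nabla v_n+\sC(d_n)\bar q_n):\nabla v_n+\gamma_0|\bar q_n|^2\Big]+(\gamma_n-\gamma_0)|\bar q_n|^2 .
\]
This is a nonnegative, hence convex, quadratic form in the trace-free matrix $\nabla v_n$ and the vector $\bar q_n$. Its coefficients converge in measure. Ioffe's theorem, applied to this form and to $F$, and the strong convergence $g_n\to g$ yield~\eqref{energy}.

If $p>2$, then $\nabla d_n\to\nabla d$ locally in $L^2$, and the identity in~\eqref{inner} passes to the limit. This is~\eqref{stat}.
\end{proof}

\section{Gradient flows in higher dimensions}\label{sec:more}
Without the fluid, the method is not tied to $N=3$. Weak solutions to the $p$-harmonic map flow were constructed for spheres by Chen, Hong and Hungerb\"uhler~\cite{CHH} and for homogeneous targets by Hungerb\"uhler~\cite{Hu}; see~\cite{KLMS} for a discussion of the general case. The next theorem applies to $F=1+|S|^p/p$ and gives energy-dissipating solutions for every closed target.

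\begin{theorem}
Let $2<p<N$ be not an integer, and assume (F1)--(F3). For every $d_0\in W^{1,p}(\Omega;\M)$ and $T>0$, there is $d\in C_w([0,T];W^{1,p})\cap H^1(0,T;L^2)$ with values in $\A$ and $d(0)=d_0$, such that $q=-\partial_td$ is the molecular field of $d$ for almost all $t$. It satisfies~\eqref{stat} and
\[
\F(d(t))+\int_0^t\|\partial_td\|_{L^2}^2\le\F(d_0)\qquad\text{for all }t\in[0,T].
\]
\end{theorem}

\begin{proof}
Use the scheme of Section~\ref{sec:scheme} with $\hat\gamma=1$, $v^k=0$ and $\tilde d^k=d^k$, omitting~\eqref{fluid}. The proof of Lemma~\ref{lem:relax} for $p>2$ does not depend on the dimension, and~\eqref{DG} takes the place of~\eqref{den}. Theorem~\ref{thm:comp} holds for all $N$. The arguments for the director in Propositions~\ref{prop:weak} and~\ref{prop:strong} and in the proof of Theorem~\ref{thm:main} therefore apply unchanged.
\end{proof}

\section{Some examples}\label{sec:ex}
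\subsection{Leslie's equations}\label{sec:leslie}
Let $\M=\mathbb S^2$ and $P=I-d\otimes d$. Given Leslie's coefficients $\mu_1,\dots,\mu_6$, put
\[
\gamma_0=\frac1{\mu_3-\mu_2},\qquad\lambda=\gamma_0(\mu_6-\mu_5),\qquad\nu=\mu_5+\mu_6-\lambda(\mu_2+\mu_3).
\]
We eliminate the corotational time derivative from the Leslie stress by means of the director equation, as in~\cite{EL}. This leads to~\eqref{EL} with $\gamma=\gamma_0$ and
\begin{align*}
\sA(d)L&=(\mu_1+\mu_5+\mu_6)(d\cdot Ld)\,d\otimes d+\mu_4L_{\sym}+\nu\,(d\otimes PL_{\sym}d)_{\sym},\\
\sB(d)L&=L_{\skw}d-\lambda PL_{\sym}d,\\
\sC(d)q&=\big(\lambda-\gamma_0(\mu_2+\mu_3)\big)(d\otimes Pq)_{\sym}.
\end{align*}
Condition~\eqref{diss} holds if
\[
\gamma_0>0,\qquad\mu_4>0,\qquad\mu_1+\mu_5+\mu_6\ge0,\qquad4\gamma_0\nu>\big(\lambda-\gamma_0(\mu_2+\mu_3)\big)^2 .
\]
The simplified system of~\cite{LW} corresponds to $\sA L=2L_{\sym}$ and $\sB=\sC=0$.

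\subsection{Oseen--Frank energy and point defects}
Let $k_1,k_2,k_3>0$ and $k=\min_ik_i$. Up to a null Lagrangian, the Oseen--Frank energy is (see~\cite{HKL})
\[
W(d,\nabla d)=k|\nabla d|^2+(k_1-k)(\di d)^2+(k_2-k)(d\cdot\curl d)^2+(k_3-k)|d\times\curl d|^2 ,
\]
a positive definite quadratic form in $\nabla d$. Fix a threshold $S_*>0$ and $2<p<3$. Let $\phi\ge0$ be smooth and convex, with $\phi=0$ on $[0,S_*]$ and $\phi(t)=t^p$ for large $t$. Then
\[
F(h,S)=c_0+W(h,S)+\phi(|S|)
\]
satisfies (F1)--(F3) for large $c_0$. Smooth terms that are affine in $S$, such as those describing chirality or a constant external field, may be added. Theorem~\ref{thm:main} applies with constant Leslie coefficients. The data may contain hedgehogs $x/|x|$.

\subsection{Oseen--Frank energy and disclination lines}
Let $3/2\le p<2$, and let $^*$ denote the Legendre transform in the matrix variable. Let $\phi\ge0$ be smooth and convex, vanishing on a long initial interval and equal to $t^{p'}$ for large $t$. Set
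\[
F=c_0+\big(W^*+\phi(|\cdot|)\big)^*,\qquad\gamma(S)=\gamma_0\max\{1,|S|/S_*\}^{2-p}.
\]
If the interval is long enough, then $F=c_0+W$ and $\gamma=\gamma_0$ for $|S|\le S_*$. The mobility has the same form as in the flow of Hupp and Mi\'skiewicz~\cite{HM}.

To check the assumptions, put $Z=F_S(h,S)$, so that $S=W^*_Z+\phi'(|Z|)Z/|Z|$. The Hessian of $W^*+\phi(|\cdot|)$ is comparable to $\jp Z^{p'-2}I$, and $\jp Z$ is comparable to $\jp S^{p-1}$. Together with $F_h=-W_h^*(h,Z)$, this gives (F1) and (F2). For large $|Z|$,
\[
F=(p'-1)|Z|^{p'}+O(|Z|^2),\qquad(SR):Z\le p'|Z|^{p'}+O(|Z|^2).
\]
Since $p'>2$ and $p'/(p'-1)=p<2$, condition (F3) holds for large $c_0$, whatever the Frank constants.

All these expressions are compatible with the symmetry $d\mapsto-d$. They therefore descend to the projective plane $\M=\{d\otimes d/\sqrt2:|d|=1\}$, which is locally isometric to $\mathbb S^2$. Here $W$ is extended to non-tangential matrices $S$ by $W(h,P(h)S)+|S-P(h)S|^2$.

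In cylindrical coordinates $(r,\vartheta,x_3)$, the disclination
\[
d=(\cos(\vartheta/2),\sin(\vartheta/2),0)
\]
defines an $\M$-valued map with $|\nabla d|=1/(2r)$, which lies in $W^{1,p}$ precisely when $p<2$. Theorem~\ref{thm:main} thus provides a global flow starting from any finite-energy configuration of such lines.

\end{document}
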